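\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}

\begin{document}

\title{The smoothed number of Pareto optima}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a $0$--$1$ optimization problem in $n$ variables with one arbitrary
objective and $d$ linear objectives, whose coefficients are independent and have
densities on $[-1,1]$ bounded by $\phi$. Let $P_d(n,\phi)$ be the largest
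possible expected number of Pareto optimal solutions. For $d\ge2$, its growth
exponent in $n$ was known to lie between $d$ and $2d$. We prove that for every
fixed $d\ge 2$ and $\phi$,
$$P_d(n,\phi)\asymp\Big(\frac{n^2}{\log n}\Big)^d .$$
For unimodal densities the order is $(n^2\phi/\log n)^d$, uniformly up to
exponentially large $\phi$. The order in $n$ is attained by i.i.d. uniform
coefficients. We also show that the classical random knapsack problem has on
average $\Theta(n^2/\log n)$ Pareto optima.
\end{abstract}

\section{Introduction}
When several criteria are maximized at once there is usually no best solution.
One looks instead for the \emph{Pareto optimal} solutions, those which cannot be
improved in one criterion without a loss in another. Their number governs the
running time of many enumeration algorithms. It can be exponential even for two
linear criteria, yet such examples are destroyed by a little noise. In the spirit
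of smoothed analysis \cite{ST}, one therefore asks how many Pareto optima an
adversary can produce when the coefficients are randomly perturbed.

We work with the standard model for this question. An \emph{instance} consists of
a set $S\subseteq\{0,1\}^n$, a function $W:S\to\RR$, and a random $D\times n$
matrix $V$ with independent entries, each having a density which is supported in
$[-1,1]$ and bounded by $\phi\ge1/2$. Let $N$ be the number of $x\in S$ that are
Pareto optimal for maximizing $W(x)$ and the $D$ coordinates of $Vx$. We set
\begin{align*}
P_d(n,\phi)&=\sup\{\EE N:\ D=d,\ W\text{ arbitrary}\},\\
Q_d(n,\phi)&=\sup\{\EE N:\ D=d+1,\ W\text{ constant}\}.
\end{align*}
In both cases there are $d+1$ criteria, and in the second all of them are
perturbed. Conditioning on the last row of $V$ shows that $Q_d\le P_d$. We write
$P_d^\circ$ and $Q_d^\circ$ for the suprema restricted to unimodal (also called
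quasiconcave) densities, so that likewise $Q_d^\circ\le P_d^\circ$. Throughout,
$\|w\|$ is the maximum norm of a vector $w$, $\min w$ is its smallest coordinate,
$\one=(1,\ldots,1)$, and $A\asymp B$ means that $A/B$ is bounded away from zero
and infinity.

The mean of $N$ is a sum of persistence probabilities. To see this, fix $y\in S$
and let $v_1,\ldots,v_n$ be the columns of $V$. For $z\subseteq\{1,\ldots,n\}$ let
$y\oplus z$ be $y$ with the bits in $z$ flipped, and put
$$
w_i=(1-2y_i)v_i,\qquad w_z=\sum_{i\in z}w_i=V(y\oplus z)-Vy .
$$
Let $\cA_y$ be the family of non-empty $z$ such that $y\oplus z\in S$ and
$W(y\oplus z)\ge W(y)$. Almost surely, distinct solutions differ in every
coordinate of $Vx$, and hence
\begin{equation}\label{persist}
\EE N=\sum_{y\in S}\PP\big(\min w_z<0\ \text{ for all }z\in\cA_y\big).
\end{equation}

The case $d=1$ of $P_d$ is well understood. Beier and V\"ocking \cite{BV} proved
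the first polynomial bound, together with a lower bound of order $n^2$. Beier,
R\"oglin and V\"ocking \cite{BRV} then showed that $P_1=O(n^2\phi)$, which is also
sharp in $\phi$ (see \cite{BGRR}). For $d\ge2$, R\"oglin and Teng \cite{RT} found
a polynomial bound whose degree grows faster than $d!$. Moitra and O'Donnell
\cite{MO} improved it to $O(n^{2d}\phi^{d(d+1)/2})$ and raised the question of
lower bounds, and Brunsch and R\"oglin \cite{BR} proved that
$P_d^\circ=O(n^{2d}\phi^d)$. The best lower bounds we know of are those of
Brunsch, Goyal, Rademacher and R\"oglin \cite{BGRR}. They are of order $n^d$ for
$d+1$ random criteria, and of order $n^{d-3/2}\phi^d$ in the smoothed model. This
leaves the exponent of $n$ anywhere between $d$ and $2d$. The next theorem shows
that it is $2d$, and that the bound $n^{2d}$ is nevertheless too large, by exactly
$d$ logarithms.

\begin{theorem}\label{thm-main}
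Let $(N_*,N_*^\circ)$ stand for $(P_d,P_d^\circ)$ with $d\ge2$, or for
$(Q_d,Q_d^\circ)$ with $d\ge1$. There are $c,C>0$, depending only on $d$, such
that for all $n\ge2$ and $\phi\ge1/2$,
\begin{equation}\label{upper}
N_*^\circ(n,\phi)\le C\Big(\frac{n^2\phi}{\log n}\Big)^d,\qquad
N_*(n,\phi)\le C\Big(\frac{n^2\phi\,\log(2\phi+2)}{\log n}\Big)^d ,
\end{equation}
and, provided $\phi\le2^{n/(4d)}$,
\begin{equation}\label{lower}
N_*(n,\phi)\ge N_*^\circ(n,\phi)\ge c\Big(\frac{n^2\phi}{\log n}\Big)^d .
\end{equation}
Moreover, let $d\ge1$, $S=\{0,1\}^n$ and $W$ be constant, and let the columns of
$V$ be i.i.d. uniform on a fixed axis-parallel box $\Omega\subset\RR^{d+1}$ of
positive volume, contained in neither $[0,\infty)^{d+1}$ nor $(-\infty,0]^{d+1}$.
Then, with constants depending on $\Omega$,
\begin{equation}\label{average}
\EE N\asymp\Big(\frac{n^2}{\log n}\Big)^d .
\end{equation}
\end{theorem}

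\begin{remark}
The box $\Omega=[0,1]\times[-1,0]$ gives the knapsack problem with independent
uniform profits and weights. By (\ref{average}), its mean number of Pareto optima
is of order $n^2/\log n$, whereas suitably chosen deterministic weights give order
$n^2$. The algorithm of Nemhauser and Ullmann \cite{NU} takes time proportional to
the sum, over $j\le n$, of the number of Pareto optima for the first $j$ items.
Its expected running time on these instances is thus of order $n^3/\log n$.
\end{remark}

\begin{remark}
Some restriction on $\phi$ is needed in (\ref{lower}), since $N\le2^n$. We do not
know whether the factor $\log(2\phi+2)$ in (\ref{upper}) is necessary. It matters
only when $\phi$ is unbounded and the densities are not unimodal.
\end{remark}

Our approach to (\ref{persist}) comes from the work of Dembo, Ding and Gao
\cite{DDG} on the persistence of iterated partial sums. They tilt their process by
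an auxiliary parameter $t$, record the location $\cK_t$ of its maximum, and
integrate the partition $\sum_k1_{\{\cK_t=k\}}=1$ over $t$. A persistence event
at $k$ forces $\cK_t=k$ on a set of parameters of definite size, which gives an
upper bound. Showing that these sets are not much larger gives a lower bound. The
integration also removes the dependence that is present for each fixed $t$. Here
$k$ is replaced by a point of the discrete cube and $t$ by a vector. The simplest
form of the argument already yields the following bound, which needs no
unimodality.

\begin{proposition}\label{prop}
For all $d,n\ge1$ and $\phi\ge1/2$,
\begin{equation}\label{crude}
P_d(n,\phi)\le e^d\,(2n^2\phi+n+1)^d .
\end{equation}
\end{proposition}

\begin{remark}
Proposition \ref{prop} implies the bounds of \cite{BRV,MO,BR} quoted above, and
lowers the power $\phi^{d(d+1)/2}$ of \cite{MO} to the optimal $\phi^d$. Several
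of our other ingredients have precedents. The optimum subject to a moving
threshold is central to \cite{BV2,BRV,MO}, and the change of measure in Section
\ref{sec-prop} resembles the comparison of shifted cubes in \cite{KV}. The second
moment computation in Section \ref{sec-lower} refines the analysis of the
integrality gap by Lueker \cite{Lu} and by Dyer and Frieze \cite{DF}. The use of
the convex hull of the solutions, and of translated copies of an instance to gain
powers of $\phi$, follows \cite{BGRR}.
\end{remark}

\section{Proof of Proposition \ref{prop}}\label{sec-prop}
Put $\eps=1/(2n\phi)\le1/n$. We say that $y$ has \emph{margin} $\eps$ if
$$
\min w_z<-\eps|z|\qquad\text{for all }z\in\cA_y .
$$
We first show, for any $D$, that this margin can be imposed at the cost of a
constant factor.

Let $X$ be an entry of $V$, with density $f$. We claim that there are random
variables $X^+\ge X+\eps$ and $X^-\le X-\eps$, and a probability density
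$\tilde f\le\phi/(1+\eps)$ supported in $[-1-\eps,1+\eps]$, such that both
$X^{\pm}$ have densities at most $(1+1/n)\tilde f$. Indeed, write $X=G(U)$ with
$U$ uniform on $(0,1)$ and $G$ the quantile function. Extend $G$ by
$G(u)=-1+u/\phi$ for $u\le0$ and $G(u)=1+(u-1)/\phi$ for $u\ge1$. Then
$G(u')-G(u)\ge(u'-u)/\phi$ for all $u<u'$. It suffices to take
$X^\pm=G(U\pm\frac1{2n})$, and to let $\tilde f$ be the density of $G(\tilde U)$
for $\tilde U$ uniform on $(-\frac1{2n},1+\frac1{2n})$.

When $f$ is unimodal we use another construction, for which $\tilde f$ is unimodal
too. With $\beta=\sup f\in[1/2,\phi]$, take
$$
X^\pm=X\pm\eps,\qquad \tilde f(x)=\frac{1}{1+2\eps\beta}\sup_{|s|\le\eps}f(x+s).
$$
The supremum lengthens each non-empty superlevel interval of $f$ by $2\eps$, so
$\tilde f$ has integral one. The remaining properties follow from
$1+\eps\le1+2\eps\beta\le1+1/n$.

Let $\tilde V$ have independent entries with the densities $\tilde f$. For fixed
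$y$, replace each entry $X$ in column $i$ of $V$ by $X^+$ if $y_i=1$, and by $X^-$
if $y_i=0$. This lowers every coordinate of every $w_i$ by at least $\eps$. Hence
the event in (\ref{persist}) implies that $y$ has margin $\eps$ for the new
matrix. The density of that matrix is at most $(1+1/n)^{nD}\le e^D$ times the
density of $\tilde V$, which does not depend on $y$. Summing over $y$, we get
\begin{equation}\label{margin}
\EE N\le e^D\,\EE\,\#\{y\in S:\ y\text{ has margin $\eps$ for }\tilde V\}.
\end{equation}
For later use, note that $(S,W,\tilde V/(1+\eps))$ is again an instance with
parameter $\phi$, and that its densities are unimodal if the original ones are.

Now let $D=d$. For $t\in\RR^d$, let $\cK_t$ be a maximizer of $W$ over
$\{x\in S:\tilde Vx\ge t\}$, when this set is non-empty. If $y$ has margin $\eps$,
then it is the unique maximizer for every $t\in\tilde Vy-[0,\eps]^d$. All these
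cubes lie in one cube $T$ of side $n(1+\eps)+\eps$. Consequently,
$$
\eps^d\,\#\{y\text{ with margin }\eps\}\le\sum_{y\in S}\int_T1_{\{\cK_t=y\}}\,dt
\le\big(n(1+\eps)+\eps\big)^d ,
$$
and (\ref{crude}) follows from (\ref{margin}).

\section{Proof of Theorem \ref{thm-main}}
From now on $D\ge2$, and we write
$$
L=\log n,\qquad h=L/n,\qquad \pi w=(w^1-w^D,\ldots,w^{D-1}-w^D)
$$
for $w=(w^1,\ldots,w^D)\in\RR^D$. Thus $w=(\pi w,0)+w^D\one$, and the change of
variables $w\mapsto(\pi w,w^D)$ preserves Lebesgue measure. We use $|\cdot|$ both
for this measure and for cardinality.

\subsection{Upper bound}
In Section \ref{sec-prop} we used the margin only through $|z|\ge1$. We gain the
logarithms by showing that a Pareto optimal solution rarely has a competitor of
nearly the same value at Hamming distance much less than $\log n$. In this
subsection $C$ denotes constants that depend only on $D$.

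\begin{lemma}\label{lem-short}
There is $\eta_0=\eta_0(D)\in(0,1/e)$ with the following property. Let
$\Theta\ge3$ and let $w_1,\ldots,w_n$ be independent random vectors in $\RR^D$.
Suppose that each has a density bounded by a countable sum $\sum_Bc_B1_B$, where
the $B$ are axis-parallel unit cubes, $c_B\ge0$ and $\sum_Bc_B\le\Theta^D$. For a
family $\cA$ of non-empty subsets of $\{1,\ldots,n\}$, let
$$
R(I)=\{\min w_z<0\ \text{ for all }z\in\cA\text{ with }z\cap I=\emptyset\}.
$$
Let $H_k$ be the event that $R(\emptyset)$ holds and that $\|w_z\|\le h$ for some
$z\in\cA$ with $k/2<|z|\le k$. Then, for $1\le k\le\eta_0L/\log\Theta$,
\begin{equation}\label{short}
\PP(H_k)\le\frac{Ck}{L}\cdot\frac1{n^2}\sum_{i,j=1}^n\PP\big(R(\{i,j\})\big).
\end{equation}
\end{lemma}

\begin{proof}
The event $R(I)$ increases with $I$ and does not involve $(w_i)_{i\in I}$. Also,
for any non-negative function $F$ of $w_1,\ldots,w_n$ and any $i$,
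\begin{equation}\label{cube}
\EE F\le\Theta^D\sup_B\,\EE\int_BF\,dw_i ,
\end{equation}
where the supremum is over non-random unit cubes. Set
$$
\lambda=\Theta^{2D}(L/k)^2,\qquad \ell=\lambda h .
$$
The assumption on $k$ gives $L\ge1/\eta_0$ and
$k\log\lambda\le2\eta_0(D+\log(1/\eta_0))L$. So, for any given constant $C'\ge1$,
a small enough $\eta_0$ ensures that
\begin{equation}\label{room}
\lambda^{C'k}L^2\le n .
\end{equation}
In particular, $h\le\ell\le1$.

Let $H_{k,j}$ be the event that $R(\emptyset)$ holds and that $\|w_z\|\le h$ for
some $z\in\cA$ with $j\in z$ and $|z|\le k$. On $H_k$, at least $k/2$ of these
events occur, so
\begin{equation}\label{mult}
\PP(H_k)\le\frac2k\sum_{j=1}^n\PP(H_{k,j}).
\end{equation}
Fix $j$ and let $\cB=\{z\setminus\{j\}:z\in\cA,\ j\in z,\ |z|\le k\}$, which we may
assume to be non-empty.

\medskip\noindent\emph{Step 1: the vector $w_j$ as a parameter.}
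For $t\in\RR^{D-1}$ and $z\in\cB$, put
$$
g_z(t)=\min\big(w_z-(t,0)\big),\qquad g(t)=\max_{z\in\cB}g_z(t).
$$
These functions are $1$-Lipschitz and do not involve $w_j$. Let $\cK_t$ be the
maximizer of $g_z(t)$ among those $z\in\cB$ for which $\|\pi w_z-t\|\le2h$, with
ties broken by a fixed order on $\cB$. If there is no such $z$, then $\cK_t$ is
undefined and any statement $i\in\cK_t$ is taken to be false. Call $t$
\emph{exposed} if $\cK_t$ is defined and $g_{\cK_t}(t)\ge g(t)-h$.

Write $-w_j=(t,0)+s\one$, so that $\min(w_z+w_j)=g_z(t)-s$. On $H_{k,j}$ we have
$g(t)<s$, and some $z\in\cB$ satisfies $\|w_z+w_j\|\le h$. For this $z$, both
$\|\pi w_z-t\|\le2h$ and $g_z(t)\ge s-h$ hold. It follows that $t$ is exposed and
that $g(t)<s\le g(t)+h$. Applying (\ref{cube}) to $w_j$ and integrating over $s$,
we obtain
\begin{equation}\label{step1}
\PP(H_{k,j})\le\Theta^Dh\,\sup_T\,\EE\big[1_{R(\{j\})}\,|\cE|\big].
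\end{equation}
Here $T$ runs over the non-random cubes of side $2$ in $\RR^{D-1}$, and $\cE$ is
the set of exposed points of $T$. We fix $T$ for the rest of the proof.

\medskip\noindent\emph{Step 2: rarely used indices are rarely pivotal.}
For $i\ne j$, let
$$
p_i=|\{t\in T:i\in\cK_t\}| .
$$
Let $g^{i,1}$ and $g^{i,0}$ be the maxima of $g_z$ over the sets $z\in\cB$ that do,
respectively do not, contain $i$. Call $i$ \emph{pivotal} at $t\in T$ if both
subfamilies are non-empty, $i\in\cK_t$, and $|g^{i,1}(t)-g^{i,0}(t)|\le3\ell$. Put
$$
\Psi(t)=\sum_{i\text{ pivotal at }t}p_i^{-1/2}\in[0,\infty].
$$

Write $w_i=(\sigma,0)+\alpha\one$, and let $\alpha$ vary while $\sigma$ and the
other vectors stay fixed. This adds $\alpha$ to those $g_z$ for which $i\in z$, and
changes none of the points $\pi w_z$. Therefore, for each $t$, the values of
$\alpha$ making $i$ pivotal at $t$ lie in an interval of length $6\ell$.
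Furthermore, the sets $\{t\in T:i\in\cK_t\}$ increase with $\alpha$, so the union
of those having measure at most $p$ itself has measure at most $p$. Thus
$$
|\{(\alpha,t):\ i\text{ is pivotal at }t,\ p_i\le p\}|\le6\ell\min(p,|T|),
$$
and consequently
$$
\int_\RR\int_T1_{\{i\text{ pivotal at }t\}}\,p_i^{-1/2}\,dt\,d\alpha
\le6\ell\int_0^\infty\min(r^{-2},|T|)\,dr\le C\ell .
$$
Call $t$ \emph{heavy} if $\Psi(t)>\lambda^2L$, and \emph{light} otherwise. We use
Markov's inequality, and in the $i$-th term of $\Psi$ we enlarge $R(\{j\})$ to
$R(\{i,j\})$ and apply (\ref{cube}) to $w_i$. Since
$\ell/(\lambda^2L)=1/(\lambda n)$, this gives
\begin{equation}\label{step2}
\EE\big[1_{R(\{j\})}\,|\{t\in T:t\text{ is heavy}\}|\big]
\le\frac{C\Theta^D}{\lambda n}\sum_{i\ne j}\PP\big(R(\{i,j\})\big).
\end{equation}

\medskip\noindent\emph{Step 3: nearby light exposed points have the same
maximizer.}
Let $\Gamma$ be the event that there are light points $t,t'\in\cE$ with
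$\|t-t'\|\le\ell$ for which $z=\cK_t$ and $z'=\cK_{t'}$ differ. For such a pair,
all coordinates of $w_z-(t,0)$ lie in $[g(t)-h,g(t)+4h]$, and the same holds with
$z',t'$ in place of $z,t$. Hence
$$
\|w_z-w_{z'}\|\le8h+2\ell\le10\ell .
$$
Also $g_z(t)\ge g(t)-h$ and $g_{z'}(t)\ge g_{z'}(t')-\ell\ge g(t)-3\ell$, so every
index in $z\setminus z'$ is pivotal at $t$. By symmetry, every index in
$z'\setminus z$ is pivotal at $t'$. Choosing $i\in z\triangle z'$, we see that
$\Gamma\subseteq\bigcup_{i\ne j}\Gamma_i$, where $\Gamma_i$ is the event that for
some set $U$ not containing $i$ or $j$, and some choice of signs,
\begin{equation}\label{tiny}
|U|\le2k,\qquad\sum_{m\in U}p_m^{-1/2}\le2\lambda^2L,\qquad
\Big\|w_i+\sum_{m\in U}\pm w_m\Big\|\le10\ell .
\end{equation}

Fix a unit cube $B$ and all vectors other than $w_i$. We bound the $p_m$ by numbers
that do not depend on $w_i\in B$. Define $\cK^0_t$ by the same rule as $\cK_t$,
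using only the sets that do not contain $i$. Define $\cK^1_t$ using only the sets
that contain $i$, with $w_i$ replaced by $0$. Whenever $\cK_t$ is defined, it
equals $\cK^0_t$ or $\cK^1_{t-\pi w_i}$. So for all $w_i\in B$,
$$
p_m\le q_m:=|\{t\in T:m\in\cK^0_t\}|+|\{t\in T-\pi B:m\in\cK^1_t\}| .
$$
As the members of $\cB$ have at most $k$ elements, $\sum_mq_m\le Ck$.

If $U$ satisfies (\ref{tiny}) for some $w_i\in B$, then
$\sum_{m\in U}q_m^{-1/2}\le2\lambda^3k$, because $L\le\lambda k$. The inequality
$\log r\le3\log\lambda+r\lambda^{-3}$, with $r=q_m^{-1/2}$, then yields
$$
\prod_{m\in U}q_m\ge\exp(-12k\log\lambda-4k).
$$
On the other hand, the sum of these products over all sets $U$ is
$\prod_m(1+q_m)\le e^{Ck}$. There are therefore at most $\lambda^{Ck}$ choices of
$U$ and of the signs. Each choice confines $w_i$ to a cube of side $20\ell$. Since
$D\ge2$, we deduce from (\ref{room}) that
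$$
|\{w_i\in B:\Gamma_i\text{ holds}\}|\le C\lambda^{Ck}\ell^2\le\frac C{\lambda n}.
$$
Another application of (\ref{cube}) gives
\begin{equation}\label{step3}
\PP\big(R(\{j\})\cap\Gamma\big)\le\frac{C\Theta^D}{\lambda n}
\sum_{i\ne j}\PP\big(R(\{i,j\})\big).
\end{equation}

To finish, cover $T$ by at most $(3/\ell)^{D-1}$ cubes of side $\ell$. Outside
$\Gamma$, the light exposed points in any one of these cubes share the same
$\cK_t=z$, so they lie within $2h$ of $\pi w_z$. Their total measure is thus at
most $(12h/\ell)^{D-1}\le C/\lambda$, where we used $D\ge2$ once more. Together
with (\ref{step2}) and (\ref{step3}), this shows that
$$
\EE\big[1_{R(\{j\})}\,|\cE|\big]\le\frac{C\Theta^D}{\lambda n}
\sum_{i=1}^n\PP\big(R(\{i,j\})\big).
$$
Substituting in (\ref{step1}) and (\ref{mult}) proves (\ref{short}), as
$\Theta^{2D}h/(k\lambda n)=k/(Ln^2)$.
\end{proof}

We now prove (\ref{upper}). Let $\bar N$ denote $N_*^\circ$ or $N_*$, and set
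$\Theta=3$ or $\Theta=2\phi+2$, respectively. Both bounds then read
\begin{equation}\label{goal}
\bar N\le C\Big(\frac{n^2\phi\log\Theta}{L}\Big)^d .
\end{equation}
Let $\eta=\eta(D)\le\eta_0$ be a small constant, chosen below. If
$\eta L<\log\Theta$, then (\ref{goal}) follows from Proposition \ref{prop}.
Otherwise, let $K\ge1$ be the largest power of two not exceeding
$\eta L/\log\Theta$, and put $\delta=K/(4n)\le h$.

Take an instance from the class defining $\bar N$, and let
$V'=\phi\tilde V/(1+\eps)$, with $\tilde V$ as in Section \ref{sec-prop}. Let $Y$
be the set of solutions having margin $1/(4n)$ for $V'$. By (\ref{margin}),
$\EE N\le e^D\EE|Y|$. For the rest of this subsection, the vectors $w_z$ are formed
from $V'$.

Each entry of $V'$ has a density $f\le1$ supported in $[-\phi,\phi]$, and
$$
\sum_{m\in\mathbb Z}\ \sup_{[m,m+1)}f\le\Theta .
$$
This is clear for $\Theta=2\phi+2$. For unimodal $f$, the interval $\{f>a\}$ meets
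at most $|\{f>a\}|+2$ of the intervals $[m,m+1)$, and we integrate this bound over
$a\in(0,1)$. Thus Lemma \ref{lem-short} applies to each family $\cA_y$. Denote the
corresponding events by $R_y(I)$. Now $R_y(I)$ says that $y$ is Pareto optimal
among the solutions that agree with it on $I$. Each of the $2^{|I|}$ subproblems
obtained by fixing the bits in $I$ is, up to scaling, in the class defining
$\bar N$. Hence
\begin{equation}\label{boot}
\sum_{y\in S}\PP\big(R_y(I)\big)\le2^{|I|}\bar N .
\end{equation}

Call $y\in Y$ \emph{crowded} if $\|w_z\|\le\delta$ for some $z\in\cA_y$. Its margin
then forces $|z|<K$. Summing (\ref{short}) over $k=1,2,4,\ldots,K$ and over $y$, we
find from (\ref{boot}) that the expected number of crowded solutions is at most
$C\eta\bar N$.

Let $x,y\in Y$ be distinct and not crowded, labelled so that $W(x)\ge W(y)$. Then
$x=y\oplus z$ with $z\in\cA_y$, and so $\|V'x-V'y\|>\delta$. All the points $V'x$
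lie in a cube of side $n\phi$. If $D=d$, at most $(n\phi/\delta+1)^d$ members of
$Y$ can therefore fail to be crowded. If $D=d+1$ and $W$ is constant, then
$V'x-V'y$ has coordinates of both signs, which implies that
$\|\pi V'x-\pi V'y\|>\delta/2$. In this case the corresponding bound is
$(4n\phi/\delta+1)^d$. Taking the supremum over instances, we arrive in both cases
at
$$
\bar N\le C\eta\bar N+C(n^2\phi/K)^d ,
$$
with $C$ independent of $\eta$. Since $\bar N\le2^n$ is finite, choosing
$\eta\le1/(2C)$ proves (\ref{goal}). After scaling $\Omega$ into $[-1,1]^{d+1}$,
the upper bound in (\ref{average}) is a special case of the bound on $Q_d$.

\subsection{Lower bound}\label{sec-lower}
We start with (\ref{average}), so $D=d+1$. As $N\ge1$, it suffices to treat large
$n$. Changing the sign of a column translates the set $\{Vx:x\in\{0,1\}^n\}$ and
does not affect $N$. We may thus assume that the columns have the symmetric density
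$f=(1_\Omega+1_{-\Omega})/(2|\Omega|)$.

For $t\in\RR^d$, we now let $\cK_t$ be a maximizer of $\min(Vx-(t,0))$ over
$x\in\{0,1\}^n$. Almost surely every $\cK_t$ is Pareto optimal, since a solution
dominating it would be strictly better in all coordinates. Let $\cG_M$ be the set
of $t$ such that $\|\pi Vx-t\|\le Mh$ for some Pareto optimal $x$. Clearly,
\begin{equation}\label{cover}
|\cG_M|\le(2Mh)^dN .
\end{equation}
We shall show that $\EE|\cG_M|\ge cn^d$ for some $M$, using $x=\cK_t$ as the
witness.

To this end we split the parameter space according to the facets of the zonotope
$Z=V[0,1]^n$. Call a $d$-element set $I$ \emph{positive} if $(v_i)_{i\in I}$ span a
hyperplane $u^\perp$ whose normal $u$ has strictly positive coordinates. We
normalize it by $\langle u,\one\rangle=1$. This event has positive probability.
Indeed, the interior of $\Omega$ contains a point with coordinates of both signs,
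so it meets such a hyperplane in a relatively open set. That set contains a basis
of the hyperplane, and small perturbations of the basis keep the normal positive.

For positive $I$ and $\theta\in(0,1)^I$, put
$$
b(I,\theta)=\sum_{i\in I}\theta_iv_i+\sum_{j\notin I}x_j^*v_j,\qquad
x_j^*=1_{\{\langle u,v_j\rangle>0\}} .
$$
Almost surely, these points form the relative interior of the facet of $Z$ with
outer normal $u$, and different sets $I$ give different facets. Each $b(I,\theta)$
is the last point of $Z$ on the line through it in direction $\one$. Hence the map
$(I,\theta)\mapsto\pi b(I,\theta)$ is injective. By exchangeability, with
$I=\{1,\ldots,d\}$,
\begin{equation}\label{facets}
\EE|\cG_M|\ge\binom nd\,\EE\Big[1_{\{I\text{ positive}\}}
\,|\det(\pi v_1,\ldots,\pi v_d)|\int_{(0,1)^d}\psi_{n,M}(\theta)\,d\theta\Big],
\end{equation}
where
$$
\psi_{n,M}(\theta)=\PP\big(\pi b(I,\theta)\in\cG_M\ \big|\ v_1,\ldots,v_d\big).
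$$
The determinant is non-zero, because $\one\notin u^\perp$. The gain from
integrating over $t$ is that in $\psi_{n,M}$ the other $n-d$ columns are still
i.i.d.

\begin{lemma}\label{lem-core}
For almost every $(v_1,\ldots,v_d)$ making $I$ positive, and every
$\theta\in(0,1)^d$, we have $\liminf_{n\to\infty}\psi_{n,M}(\theta)>0$ for all
sufficiently large $M$.
\end{lemma}

\begin{proof}
We may assume that $v_1$ is an interior point of $\Omega$ or of $-\Omega$.
Constants in this proof may depend on $\Omega$, $v_1,\ldots,v_d$ and $\theta$. For
$j>d$ write
$$
(1-2x_j^*)v_j=\xi_j-\alpha_j\one,\qquad \xi_j\in u^\perp,\quad\alpha_j\ge0 .
$$
The pairs $(\alpha_j,\xi_j)$ are i.i.d., with density $c_uf(\xi-\alpha\one)$ on
$[0,\infty)\times u^\perp$ for some constant $c_u$. Let
$\rho=c_u\int_{u^\perp}f>0$, and let $\mu$ be the probability measure on $u^\perp$
with density $c_uf/\rho$. It is symmetric, and has bounded support and bounded
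density. Put $\nu=\rho n$ and $a_j=\nu\alpha_j$.

Describe a solution $x$ by the sets $J=\{i\le d:x_i=1\}$ and
$A=\{j>d:x_j\ne x_j^*\}$. Write $a_A$ and $\xi_A$ for sums over $A$, and let
$y_J=\sum_{i\le d}(1_{\{i\in J\}}-\theta_i)v_i$, which is a non-zero vector of
$u^\perp$. With $b=b(I,\theta)$ we have
$$
Vx-b=y_J+\xi_A-\nu^{-1}a_A\one .
$$
The function $\gamma(y)=-\min y$ satisfies $c\|y\|\le\gamma(y)\le\|y\|$ on
$u^\perp$, because $u$ is positive. For $t=\pi b$, the solution $\cK_t$ minimizes
$$
\Delta(J,A)=a_A+\nu\gamma(y_J+\xi_A),
$$
and $\pi Vx-t=\pi(y_J+\xi_A)$. It is therefore enough to find $M_0$ such that, with
probability bounded away from zero,
\begin{equation}\label{target}
\min\Delta<L^3\quad\text{and every minimizer satisfies}\quad
\nu\gamma(y_J+\xi_A)\le M_0L .
\end{equation}

The event (\ref{target}) depends only on the points $(a_j,\xi_j)$ with
$a_j\le L^3$. No face of $\Omega$ is parallel to $u^\perp$, so
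$\int_{u^\perp}|f(\xi-\alpha\one)-f(\xi)|\,d\xi\le C\alpha$. By this bound and the
Poisson approximation to the binomial law, these points are within total variation
distance $O(L^6/n)$ of a Poisson process of intensity $da\otimes\mu$ on
$[0,L^3]\times u^\perp$. We may thus assume, after relabelling, that
$a_1<a_2<\cdots$ is a Poisson process of rate one on $(0,\infty)$, and that the
$\xi_j$ are i.i.d. with law $\mu$ and independent of it.

Let $C_0=9d^2$. For a small enough constant $\eta>0$, the following two properties
hold with probability tending to one:
\begin{gather}
j/2\le a_j\le2j\quad\text{for all }j\ge L,\label{lln}\\
\#\{A:\ |A|\le\eta L,\ a_A\le2C_0L^2\}\le n^{1/2}.\label{few}
\end{gather}
The first is the law of large numbers. For the second, put $\beta=\sqrt{2C_0}$. The
expected number of sets in (\ref{few}) is
$$
\sum_{k\le\eta L}\frac{(\beta L)^{2k}}{(k!)^2}
\le\Big(\sum_{k\le\eta L}\frac{(\beta L)^k}{k!}\Big)^2
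\le(e\beta/\eta)^{2\eta L}\le n^{1/4},
$$
and Markov's inequality applies. We condition on a sequence $(a_j)$ satisfying
(\ref{lln}) and (\ref{few}). All estimates below are uniform over such sequences.

By continuity, we can choose $s>0$ so that the weights
$$
\omega_A=\nu^{-d}L^{-d/2}\big((s-a_A)^+\big)^d
$$
sum to one over all finite sets $A$. For $j_0=\lceil2dL\rceil$, the set
$\{1,\ldots,j_0\}$ has at least $n^{4d/3}$ subsets, and all of them satisfy
$a_A\le2j_0^2$. For large $n$ this forces $s\le2j_0^2+1\le C_0L^2$. From now on we
consider only sets with $a_A<s$. By (\ref{lln}) they satisfy $|A|\le C_1L$, for a
constant $C_1\ge1$. Call such a set \emph{small} if $|A|\le\eta L$, and
\emph{large} otherwise.

Let $E_{J,A}=\{\Delta(J,A)<s\}$. This event says that $\xi_A$ lies in a simplex
around $-y_J$, of diameter $o(1)$ and of volume a constant times
$L^{d/2}\omega_A$. We use the local limit theorem for bounded densities
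\cite[Theorem 19.1]{BRR}, by which the density of $k^{-1/2}(\xi_1+\cdots+\xi_k)$
converges uniformly to a centred non-degenerate Gaussian density. It follows that
the density of $\xi_1+\cdots+\xi_k$ is at most $Ck^{-d/2}$ for all $k\ge1$, and at
least $ck^{-d/2}$ on any fixed bounded set when $k$ is large. Therefore
\begin{equation}\label{first}
\PP(E_{J,A})\asymp\omega_A\quad\text{for large }A,\qquad
\PP(E_{J,A})\le n^{-3/4}\quad\text{for all }A .
\end{equation}
The second bound holds also for $A=\emptyset$, since $y_J\ne0$. As
$\omega_A\le n^{-3/4}$, it follows from (\ref{few}) that the small sets contribute
$o(1)$ both to $\sum\omega_A$ and to $\sum\PP(E_{J,A})$.

Let $X$ count the large sets $A$ for which $E_{\emptyset,A}$ occurs, so that
$\EE X\asymp1$. Consider two distinct large sets, labelled so that
$|A'\setminus A|\ge|A\setminus A'|$, and condition on $(\xi_j)_{j\in A}$. If
$|A\triangle A'|>\eta L$, then the conditional density of $\xi_{A'}$ is at most
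$CL^{-d/2}$, and
$$
\PP(E_{\emptyset,A}\cap E_{\emptyset,A'})\le C\omega_A\omega_{A'} .
$$
If $|A\triangle A'|\le\eta L$, the conditional density is still bounded, and this
probability is at most $n^{-3/4}\PP(E_{\emptyset,A})$. For each $A$ there are at
most $n^{1/2}$ sets $A'$ of the second kind, by (\ref{few}) applied to
$A\triangle A'$. Hence $\EE X^2\le C$, and by the Cauchy--Schwarz inequality,
\begin{equation}\label{hit}
\PP(\min\Delta<s)\ge\PP(X\ge1)\ge c_1>0 .
\end{equation}

Finally, call $A$ \emph{cheap} if $a_A\le s-M_0L$, where $M_0\ge16C_1$. By
(\ref{lln}), for each cheap $A$ there are at least $M_0L/8$ indices $j\notin A$
with $a_j\le M_0L/2$. Each of them satisfies
$\omega_{A\cup\{j\}}\ge2^{-d}\omega_A$. A set of positive weight can be written as
$A\cup\{j\}$ with $j\notin A$ in at most $C_1L$ ways. Double counting gives
$$
\frac{M_0L}{8}\,2^{-d}\sum_{A\text{ cheap}}\omega_A\le C_1L .
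$$
In view of (\ref{first}), the probability that $E_{J,A}$ occurs for some $J$ and
some cheap $A$ is at most $C/M_0+o(1)$. For large $M_0$ and $n$ this is less than
$c_1/2$. So by (\ref{hit}), with probability at least $c_1/2$ every minimizer has
both $\Delta(J,A)<s$ and $a_A>s-M_0L$. These two inequalities imply
(\ref{target}).
\end{proof}

By Lemma \ref{lem-core}, there is one integer $M$ for which
$\liminf_n\psi_{n,M}(\theta)>0$ on a set of $(v_1,\ldots,v_d,\theta)$ of positive
measure. Fatou's lemma and (\ref{facets}) give $\liminf_nn^{-d}\,\EE|\cG_M|>0$.
With (\ref{cover}) we get $\EE N\ge c(n/h)^d$, which completes the proof of
(\ref{average}).

It remains to prove (\ref{lower}), and it suffices to do so for $Q_d^\circ$. When
$\phi<24d$, it follows from (\ref{average}) with $\Omega=[-1,1]^D$. Suppose then
that $24d\le\phi\le2^{n/(4d)}$, and set
$$
q=\Big\lfloor\log_2\frac{\phi}{24d}\Big\rfloor,\qquad \delta=\frac{3n}{\phi}.
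$$
Every column will be a non-random vector plus an independent noise, uniform on
$[-1/\phi,1/\phi]^D$. The first $n_0=\lfloor n/2\rfloor$ columns have mean zero.
Among the others, for each $1\le r\le d$ and $0\le l<q$, we reserve a block of
$\lceil2^{l+1}\delta\rceil$ columns. The columns of this block have equal means,
which add up to $2^l\delta(e_r-e_D)$, where $e_1,\ldots,e_D$ is the standard basis.
The blocks use at most $d(2^{q+1}\delta+q)\le n/2$ columns, and any unused columns
get mean zero. All means have norm at most $1/2$, so the entries lie in $[-1,1]$
and have unimodal densities bounded by $\phi$.

Let $S$ consist of the vectors that are arbitrary on the first $n_0$ coordinates,
constant on each block, and zero on the unused coordinates. The $2^{qd}$ choices on
the blocks give distinct values of $\EE[Vx]$, all lying in $\delta\mathbb Z^D$ and
having coordinate sum zero. The difference of two such values has one coordinate at
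least $\delta$ and another at most $-\delta$. Since
$\|Vx-\EE[Vx]\|\le n/\phi=\delta/3$, solutions that differ on the blocks never
dominate each other. For each choice on the blocks, the points $Vx$ form a
translate of those generated by the first $n_0$ columns. Scaling does not affect
Pareto optimality, so (\ref{average}) for $\Omega=[-1,1]^D$ yields
$$
\EE N\ge2^{qd}\,c\Big(\frac{n_0^2}{\log n_0}\Big)^d
\ge c'\Big(\frac{n^2\phi}{\log n}\Big)^d ,
$$
where $c'>0$ depends only on $d$. This is (\ref{lower}).

\end{document}
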